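\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{te}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{prob}{Problem}[section]
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}\newcommand{\A}{\mathbb A}
\newcommand{\QM}{\mathcal{QM}}\newcommand{\CM}{\mathcal M}\newcommand{\CO}{\mathcal O}
\newcommand{\CA}{\mathcal A}\newcommand{\CB}{\mathcal B}\newcommand{\CC}{\mathcal C}
\newcommand{\CF}{\mathcal F}\newcommand{\CJ}{\mathcal J}
\newcommand{\Fl}{\mathrm{Fl}}\newcommand{\mC}{\mathrm{mC}}\newcommand{\gr}{\mathrm{gr}}
\newcommand{\uO}{\underline{\Omega}}\newcommand{\oZ}{\mathring Z}
\newcommand{\bT}{\mathbf T}\newcommand{\bQ}{\mathbf Q}
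\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\pf}{\noindent{\it Proof}: }

\title{\bf On Macdonald polynomials and differential forms\\ on spaces of quasi-maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent For every simple group $G$, the Macdonald polynomials $P_\lambda(q,t)$ are represented as limits of equivariant Euler characteristics of twisted differential forms on the spaces of quasi-maps from $\PP^1$ to the flag variety. The forms are the Du Bois complexes, which we identify with perverse coherent minimal extensions from the smooth locus. At $t=0$ one recovers the $q$-Whittaker functions. A version for intersection cohomology extends the $SL(N)$ formula of Braverman, Finkelberg and Shiraishi to all $G$. Their conjecture on the scheme of arcs, read literally, is shown to require a different normalization already for $SL(3)$.
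\end{abstract}

\section*{Introduction}

In \cite{GLO} Gerasimov, Lebedev and Oblezin identified a specialization of the class one $q$-deformed $\mathfrak{gl}_{\ell+1}$-Whittaker function with the limit, as $d\to\infty$, of the characters of $H^0(\QM_d(\PP^\ell),\CO(n))$. Here $\QM_d(\PP^\ell)$ is the space of quasi-maps $\PP^1\to\PP^\ell$ of degree $d$. Braverman and Finkelberg \cite{BF1}, \cite{BF2} removed the specialization by working with the spaces $\QM^\alpha$ of quasi-maps to the full flag variety of a simply laced group $G$, and Kato \cite{Ka} treated all simple groups. The limiting character is $P_\lambda(q,0)/\prod_i(q;q)_{\lambda_i}$, where $P_\lambda(q,t)$ is the Macdonald polynomial. The parameter $t$ was brought in by Braverman, Finkelberg and Shiraishi \cite{BFS}. For $G=SL(N)$ they obtained $P_\lambda(q,t)$ from differential forms on the Laumon resolution of $\QM^\alpha$. This resolution is special to type $A$. For other groups \cite{BFS} offers a conjecture, in which forms on the resolution are replaced by perverse coherent minimal extensions $j_{!*}\Omega^p$ on a scheme of arcs. We know of no earlier result of this kind outside type $A$.

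The aim of this paper is to obtain $P_\lambda(q,t)$ from quasi-maps for all $G$, simply laced or not. The main result is Theorem \ref{main}. It says that the minimal extension $j_{!*}\Omega^p$ from the smooth locus of $\QM^\alpha$ exists, that it is the Du Bois complex, and that for dominant $\lambda$
$$
\lim_{\alpha\to\infty}\sum_p(-t)^p\,\chi\bigl(\QM^\alpha,j_{!*}\Omega^p\otimes\CO(\lambda)\bigr)
=\frac1{(1-t)^r}\prod_{i=1}^r\frac{(t;q)_{\lambda_i}}{(q;q)_{\lambda_i}}\;P_\lambda(q,t),
$$
where $r$ is the rank. For other $\lambda$ the limit is zero. Behind this lies a formula with no normalizing factor: $P_\lambda$ is the sum, over all degrees, of the twisted Hirzebruch genera of the spaces of genuine maps (Theorem \ref{open}).

These results bear on the conjecture of \cite{BFS} in two ways. The conjectured expression, apart from a product independent of $\lambda$, is produced for every $G$ by the intersection cohomology Hodge module of $\QM^\alpha$ (Theorem \ref{ic}). On the other hand, if $j_{!*}$ on the scheme of arcs is defined by the usual support and cosupport conditions, the conjecture fails for $SL(3)$ at first order in $t$, and the answer to that order is the one displayed above (Proposition \ref{counter}). As in \cite{GLO}, we treat the semi-infinite space as a limit of finite-dimensional ones. We do not prove the corrected formula on the infinite type scheme itself, and we compute Euler characteristics rather than individual cohomology groups.

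Several ideas come from earlier work. Localization on quasi-maps, with a product of two zastava spaces at each fixed point, follows \cite{GL} and \cite{BF2}. The action of Demazure--Lusztig operators on motivic Chern classes of Schubert cells is due to \cite{AMSS} and \cite{MNS}; we use a semi-infinite version of it, and symmetrize as in Cherednik's treatment of the affine Knizhnik--Zamolodchikov equations \cite{Ch}. Wedging with a symplectic form to get vanishing theorems appears in \cite{Kal} and \cite{Ti}; here it is applied to a form with logarithmic poles. The estimates of weights are in the style of \cite{Te} and \cite{We}.

The plan is as follows. Section 1 recalls Macdonald polynomials. Section 2 collects facts on quasi-maps and logarithmic forms. In Section 3 the results are stated and reduced to two assertions. Section 4 proves a Lefschetz theorem for zastava spaces. It is used in Section 5 to prove the formula for genuine maps, and in Section 6 to identify the minimal extension. Section 7 discusses the scheme of arcs.

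\section{Macdonald polynomials}

We begin with notation. Let $G$ be a simple simply connected complex group of rank $r$, with opposite Borel subgroups $B=TU$, $B_-=TU_-$ and Weyl group $W$. Let $R=R_+\sqcup R_-$ be the roots, $a_i$ the simple roots, $\omega_i$ the fundamental weights, $\rho=\sum\omega_i$, and $P$ the weight lattice. Let $\Lambda$ be the coroot lattice and $\Lambda_+$ the semigroup spanned by the positive coroots. The letter $\theta$ always denotes a positive coroot. For $\lambda\in P$ and $\beta\in\Lambda$ put
$$\lambda_i=\la\lambda,a_i^\vee\ra,\qquad \beta_i=\la\omega_i,\beta\ra,\qquad|\beta|=\la\rho,\beta\ra,\qquad (u;q)_n=\prod_{k=0}^{n-1}(1-uq^k).$$

The affine Weyl group $W_a=W\ltimes\Lambda$ acts on $P\oplus\Z\delta$, with translations $\tau_\beta(\mu)=\mu+\la\mu,\beta\ra\delta$. We set $q=e^\delta$. The affine roots are the elements of $R+\Z\delta$. The simple ones are $a_1,\dots,a_r$ and $a_0=\delta-(\text{highest root})$, with reflections $s_i$. For an affine root $b$ put
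$$c_b=\frac{1-te^{-b}}{1-e^{-b}},\qquad\text{so that}\quad c_b+c_{-b}=1+t.$$
The Demazure--Lusztig operators
\begin{equation}\label{DL}
T_i=(1+s_i)\circ c_{a_i}-1=t+c_{-a_i}(s_i-1),\qquad 0\le i\le r,
\end{equation}
satisfy the relations of the affine Hecke algebra, so $T_x$ is defined for $x\in W_a$. Put $Y^\eta=t^{-|\eta|}T_{\tau_{-\eta}}$ for dominant $\eta\in\Lambda$, and extend to $\Lambda$ by multiplicativity. For $f=\sum f_\eta e^\eta\in\Z[\Lambda]^W$ the operator $f(Y)=\sum f_\eta Y^\eta$ commutes with all $T_i$.

\begin{te}[{\cite[Ch.\ 4, 5]{M}}]\label{mac}
The Macdonald polynomials $P_\lambda=e^\lambda+\cdots$, for dominant $\lambda$, attached to the weight function $\prod_{a\in R}(e^a;q)_\infty/(te^a;q)_\infty$, form a basis of $\Q(q,t)[P]^W$, and
\begin{equation}\label{eig}
f(Y)P_\lambda=\Big(\sum_\eta f_\eta\, q^{-\la\lambda,\eta\ra}t^{-|\eta|}\Big)P_\lambda,\qquad f\in\Z[\Lambda]^W.
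\end{equation}
\end{te}
These eigenvalues separate dominant weights. Hence \eqref{eig} determines $P_\lambda$ up to a scalar, over any extension of $\Q(q,t)$.

For example, if $G=SL(\ell+1)$ and $z_1,\dots,z_{\ell+1}$ are the weights of the vector representation, then
$$\frac{(t;q)_n}{(q;q)_n}P_{n\omega_1}=\sum_{n_1+\dots+n_{\ell+1}=n}\ \prod_j\frac{(t;q)_{n_j}}{(q;q)_{n_j}}z_j^{n_j}.$$
At $t=0$ this is the specialized Whittaker function of \cite{GLO}.

\section{Counting holomorphic forms}

This section sets up the geometry and proves two lemmas on torus actions. All varieties are reduced and quasi-projective over $\C$.

\subsection{Quasi-maps and zastava spaces}

Let $V_i$ be the irreducible $G$-module with lowest weight $-\omega_i$ and lowest vector $o_i$. The flag variety $\Fl\subset\prod\PP(V_i)$ is the orbit of $o=([o_i])$. A quasi-map of degree $\alpha\in\Lambda_+$ is a collection of nonzero polynomials $v_i\in V_i[z]$ with $\deg v_i\le\alpha_i$, each taken up to a scalar, such that $([v_i(z)])\in\Fl$ for generic $z$. Quasi-maps form an irreducible projective variety $\QM^\alpha$ of dimension $\dim\Fl+2|\alpha|$, with line bundles $\CO(\lambda)=\boxtimes\,\CO(\lambda_i)$. The torus $\bT=T\times\C^*$ acts on it, the coefficient of $z^k$ having weight $q^k$. All Euler characteristics are characters of $\bT$.

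The zeros of the $v_i$, viewed as binary forms of degrees $\alpha_i$, form a $\Lambda_+$-valued divisor on $\PP^1$ called the defect. Quasi-maps without defect form the smooth variety $\CM^\alpha$ of maps. Multiplication of the $v_i$ by scalar polynomials gives finite maps $\QM^\beta\times\prod_i\PP^{\alpha_i-\beta_i}\to\QM^\alpha$ and a stratification
\begin{equation}\label{strat}
\QM^\alpha=\bigsqcup_{0\le\beta\le\alpha}\CM^\beta\times\prod_i\PP^{\alpha_i-\beta_i}.
\end{equation}

The zastava space $Z^\beta\subset\QM^\beta$ consists of the collections $v_i=o_iz^{\beta_i}+(\text{lower terms})$. It is affine of dimension $2|\beta|$, and we put $\oZ^\beta=Z^\beta\cap\CM^\beta$. It is acted on by $B_-$, by $\C^*$ and by translations of $z$. We give the coefficient of $z^{\beta_i-k}$ the \emph{degree} $k$. This is a positive grading, with vertex $0=(o_iz^{\beta_i})$. The $o_i$-components $Q_i$ of the $v_i$ define a map $\pi:Z^\beta\to\A^\beta=\prod\mathrm{Sym}^{\beta_i}\A^1$. The divisor $\pi(f)$ is supported at the points where $f$ has a defect or leaves the big cell $Uo$. The torus $T$ contracts $Z^\beta$ along the fibres of $\pi$ onto the section $\A^\beta=\{(Q_io_i)\}$. We use the following known facts.

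\smallskip\noindent
(Z1) \cite{FM}, \cite[\S2]{BFGM}. Zastava spaces are defined for any smooth curve, and they factorize: over pairs of disjoint divisors, $Z^{\beta+\gamma}$ pulls back to $Z^\beta\times Z^\gamma$, compatibly with defects.

\smallskip\noindent
(Z2) \cite{FKMM}, \cite[\S1.4, Thm.\ 1.6]{BDF}. The variety $\oZ^\beta$ is smooth and affine and has a $B_-$-invariant symplectic form $\sigma$. Its complement in $Z^\beta$ is the zero set of a regular function $\Phi$. Let $w_{i,k}$ be the roots of $Q_i$, let $R_i$ be the component of $v_i$ of weight $a_i-\omega_i$, and put $y_{i,k}=R_i(w_{i,k})\prod_{j\ne i}Q_j(w_{i,k})^{\la a_i,a_j^\vee\ra/2}$. Up to constants,
$$\sigma=\sum d_i\,d\log y_{i,k}\wedge dw_{i,k},\qquad\Phi=\prod y_{i,k}^{d_i},$$
where $d_i=(a_i^\vee,a_i^\vee)/2$ and short coroots have square length $2$. Factorization multiplies $y_{i,k}$ by powers of the differences between $w_{i,k}$ and the points of the other divisor.

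\smallskip
Thus $\sigma$ and $\Phi$ are translation invariant, and $\sigma$ has degree $1$. The function $\Phi$ is $U_-$-invariant, being a unit on $\oZ^\beta$. For $\beta\neq0$ it has positive degree, and its $T$-weight is $-\beta^*$, where $\beta^*=\sum d_i\beta_ia_i$. Note that $\la\beta^*,\beta\ra=(\beta,\beta)>0$.

\begin{lem}\label{local}
(a) Near the point $(o_iz^{\beta_i})$, the variety $\QM^\alpha$ is $\bT$-equivariantly, in the \'etale topology, a $U$-torsor over $Z^\beta\times Z^{\alpha-\beta}$, the second factor being taken in the coordinate $z^{-1}$. This description respects defects.

(b) Near a quasi-map with defects $\gamma^{(1)},\dots,\gamma^{(k)}$ at distinct points, $\QM^\alpha$ is \'etale locally the product of $\prod Z^{\gamma^{(j)}}$ and a smooth variety.
\end{lem}
\pf The zastava space of the curve $\PP^1$ classifies $U$-bundles with a generically transversal generalized $B_-$-structure. Such $U$-bundles are trivial, with automorphism group $U$. So the open subset of $\QM^\alpha$ where all $Q_i\ne0$ is a $U$-torsor over that space, and (a) follows from (Z1). For (b), first move the quasi-map by $G$ so that the underlying map sends the defect points into the big cell. $\Box$

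\subsection{Logarithmic forms and motivic Chern classes}

Let $S\to X$ be a morphism with $S$ smooth. Choose a smooth $\bar S\supset S$ with a projective morphism $\varpi:\bar S\to X$, such that $D=\bar S\setminus S$ is a simple normal crossing divisor. Do this equivariantly when a group acts. Put
$$\CA^p(S)=R\varpi_*\Omega^p_{\bar S}(\log D)(-D),\qquad\CB^p(S)=R\varpi_*\Omega^p_{\bar S}(\log D).$$
These complexes do not depend on $\bar S$. They are compatible with products and \'etale base change, and passing to the quotient of $S$ by a free action of a finite group over $X$ replaces them by their invariants. Up to shift, $\CA^p$ and $\CB^{\dim S-p}$ are Grothendieck dual. They are the graded de Rham complexes of the $!$- and $*$-direct images of the constant Hodge module \cite{Sa}. If $S\to X$ is affine and quasi-finite, these direct images are perverse, and therefore
\begin{equation}\label{saito}
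\mathcal H^i\CA^p(S)=\mathcal H^i\CB^p(S)=0\qquad\text{for }i+p>\dim S.
\end{equation}
Let $\uO^p_X$ be the $p$-th Du Bois complex \cite[Ch.\ 7]{PS}. It equals $\Omega^p_X$ for smooth $X$. For a closed $X'\subset X$ with smooth complement there is a triangle $\CA^p(X\setminus X')\to\uO^p_X\to\uO^p_{X'}$.

The equivariant motivic Chern class $\mC(S)\in K^{\bT}(X)[t]$ is defined for any equivariant morphism $S\to X$; see \cite{BSY}, \cite{AMSS}. It is additive in $S$ and commutes with products and proper direct images. For smooth $S$ it equals $\sum(-t)^p[\CA^p(S)]$, and $\mC(X)=\sum(-t)^p[\uO^p_X]$. Under a smooth base change it is pulled back and multiplied by $\sum(-t)^p[\Omega^p_{\rm rel}]$.

Let $S$ be an invariant subvariety of a product of projective spaces, and $x$ an isolated fixed point of that product. Denote by $m_x(S)$ the contribution of $x$ to the localization formula for $\mC(S)$. It is a polynomial in $t$ whose coefficients are rational functions on $\bT$, and it depends only on the \'etale local structure at $x$ of $S$ and its closure. A smooth direction with cotangent weight $e^{-b}$ contributes the factor $c_b$.

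\begin{lem}\label{weights}
Let $X$ be affine with a $\C^*$-action for which $\C[X]$ is non-negatively graded, and let $S\to X$ be equivariant with $S$ smooth.

(a) $H^\bullet(X,\CA^p(S))$ and $H^\bullet(X,\CB^p(S))$ have non-negative degrees.

(b) If the image of $S$ contains no fixed point, then $H^\bullet(X,\CA^p(S))$ has positive degrees.

(c) If $\C[X]_0=\C$, then $H^i(X,\CB^p(S))_0=\gr_F^pH^{i+p}(S,\C)$, where $F$ is the Hodge filtration.
\end{lem}
\pf The variety $\bar S$ is filtered by its attracting Bia{\l}ynicki-Birula cells, so it suffices to bound the degrees in the local cohomology along each cell. At a fixed point take homogeneous coordinates $u_j$ of degrees $e_j$, with $D=\{\prod_{j\in I}u_j=0\}$. The local cohomology is built from monomials in which the $u_j$ with $e_j<0$ have negative exponents and the others have non-negative exponents. Hence the degrees are at least
$$\sum_{j\in I,\ e_j<0}|e_j|\quad\text{for }\Omega^p(\log D),\qquad\qquad\sum_{j\in I,\ e_j>0}e_j\quad\text{for }\Omega^p(\log D)(-D).$$
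This gives (a). The repelling manifold $\{u_j=0:e_j>0\}$ maps to $X^{\C^*}$. In case (b) it lies in $D$, so $e_j>0$ for some $j\in I$.

For (c), embed $\bar S$ equivariantly in a smooth projective $\hat S$ such that $\hat D=\hat S\setminus S$ has simple normal crossings. Then $\hat S\setminus\bar S$ is a union of attracting cells contained in $\hat D$. For these cells the first sum is positive. So $H^i(\bar S,\Omega^p(\log D))_0=H^i(\hat S,\Omega^p(\log\hat D))_0$. The whole of $H^i(\hat S,\Omega^p(\log\hat D))$ is $\gr^p_FH^{i+p}(S)$, on which $\C^*$ acts trivially. $\Box$

\begin{lem}\label{limit}
Let $\xi$ be a cocharacter of $\bT$, and substitute $e^\mu\mapsto\varepsilon^{\la\mu,\xi\ra}e^\mu$ in $m_x(S)$. The result is regular at $\varepsilon=0$. If $x$ has an invariant affine neighbourhood in the closure of $S$ whose coordinate ring is non-negatively graded by $\xi$, then the value at $\varepsilon=0$ is $m_x(S^\xi)$.
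\end{lem}
\pf By additivity, for the first claim we may replace $S$ by a smooth projective variety mapping to the ambient space. In its localization formula each normal Chern root $u$ gives a factor $(1-tu\varepsilon^k)/(1-u\varepsilon^k)$, which is regular at $\varepsilon=0$ for every $k$. For the second claim apply Lemma \ref{weights}(b) to smooth strata of $S\setminus S^\xi$. $\Box$

\section{$K$-theory of quasi-maps and Macdonald polynomials}

Here we state the results. Let $j$ be the embedding of the smooth locus of $\QM^\alpha$. Call $\CF\in D^b_{\rm coh}(\QM^\alpha)$ a \emph{minimal extension} of $j^*\CF$ if, for each scheme point $x$ of the singular locus, of codimension $c$ in $\QM^\alpha$,
\begin{equation}\label{ICcond}
\mathcal H^i(\CF)_x=0\ \text{ for }i\ge\lfloor c/2\rfloor,\qquad H^i_x(\CF)=0\ \text{ for }i\le\lfloor c/2\rfloor .
\end{equation}
These are the conditions of \cite[\S4]{AB} for the perversity $\lfloor c/2\rfloor$. If $\CF$ and $\CF'$ satisfy them, the local cohomology of $R\mathcal Hom(\CF,\CF')$ at each such $x$ starts in degree at least $2$. Hence $\mathrm{Hom}(\CF,\CF')=\mathrm{Hom}(j^*\CF,j^*\CF')$, and a minimal extension is unique if it exists. We denote it by $j_{!*}$. Put
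$$H^\alpha_\lambda=\chi\bigl(\mC(\QM^\alpha)\otimes\CO(\lambda)\bigr)=\sum_p(-t)^p\chi\bigl(\uO^p_{\QM^\alpha}\otimes\CO(\lambda)\bigr),\qquad E^\alpha_\lambda=\chi\bigl(\mC(\CM^\alpha)\otimes\CO(\lambda)\bigr).$$
The notation $\alpha\to\infty$ means that $\la a_i,\alpha\ra\to\infty$ for all $i$. Limits are taken coefficientwise in $q$ and $t$.

\begin{te}\label{main}
Let $G$ be any simple simply connected group.

(i) For all $\alpha$ and $p$, the minimal extension $j_{!*}\Omega^p$ exists and equals $\uO^p_{\QM^\alpha}$.

(ii) If $\lambda$ is not dominant, then $\lim_{\alpha\to\infty}H^\alpha_\lambda=0$. If $\lambda$ is dominant, then
\begin{equation}\label{mainf}
\lim_{\alpha\to\infty}H^\alpha_\lambda=\frac1{(1-t)^r}\prod_{i=1}^r\frac{(t;q)_{\lambda_i}}{(q;q)_{\lambda_i}}\;P_\lambda(q,t).
\end{equation}
\end{te}

\begin{te}\label{open}
For dominant $\lambda$ one has $E^\alpha_\lambda\in\Z[q,t][P]$, and
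$$\sum_{\alpha\in\Lambda_+}E^\alpha_\lambda=P_\lambda(q,t).$$
\end{te}
Theorem \ref{open} is proved in Section 5, and Theorem \ref{main}(i) in Section 6.

\medskip\noindent{\it Proof of Theorem \ref{main}(ii)}: Let $h_n(l)=\sum_p(-t)^p\chi(\PP^n,\Omega^p(l))$, where the coordinates on $\PP^n$ have weights $1,q,\dots,q^n$. By \eqref{strat},
\begin{equation}\label{HE}
H^\alpha_\lambda=\sum_{0\le\beta\le\alpha}E^\beta_\lambda\prod_ih_{\alpha_i-\beta_i}(\lambda_i).
\end{equation}
For $l\ge0$, localization and the $q$-binomial theorem give
\begin{equation}\label{hgen}
\sum_nu^nh_n(l)=\frac{(q^{l+1}u;q)_\infty}{(tq^lu;q)_\infty}\,\frac{(tqu;q)_\infty}{(u;q)_\infty}=\frac{(tu;q)_l}{(1-tu)(u;q)_{l+1}}.
\end{equation}
So $h_n(l)$ tends to $(t;q)_l/\bigl((1-t)(q;q)_l\bigr)$, and \eqref{mainf} follows from Theorem \ref{open}.

Now let $\lambda_i<0$, and consider the map from $\QM^\alpha$ that forgets $v_i$. The remaining $v_j$ define a map of $\PP^1$ to the partial flag variety obtained by contracting the lines of $\Fl$ in direction $i$. These lines give a rank two subbundle $\mathcal E\subset V_i\otimes\CO_{\PP^1}$, and the fibre of the forgetful map is $\PP H^0(\mathcal E(\alpha_i))$. The dual of $\det\mathcal E$ corresponds to the weight $2\omega_i-a_i$, a non-negative combination of the $\omega_j$ with $j\ne i$. Hence $\deg\mathcal E\ge-\la2\omega_i-a_i,\alpha\ra$, and the fibres are linear spaces of dimensions $n\ge\la a_i,\alpha\ra+1$. Over suitable strata of the base they are pulled back from the universal family over a Grassmannian. By Bott's formula, $\Omega^p_{\PP^n}(\lambda_i)$ has no cohomology for $p\le n+\lambda_i$. So smooth base change and additivity show that $H^\alpha_\lambda$ contains only powers $t^p$ with $p\ge\la a_i,\alpha\ra+\lambda_i+2$. $\Box$

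\begin{rem}
For simply laced $G$ the space $\QM^\alpha$ has rational singularities \cite{BF1}. Then $\uO^0=\CO$, and \eqref{mainf} at $t=0$ is the character formula of \cite{BF2}. As a check for $t\neq0$, let $G=SL(2)$ and $\lambda=2\omega_1$, and let $\chi_2$ be the adjoint character. In degree $0$ we get $\chi_2-t$. In degree $1$ the space of maps is $\PP^3$ minus a quadric, and we get $q(1-t^2)$. These are the first two terms of $P_\lambda=\chi_2-t+q(1-t^2)/(1-qt)$.
\end{rem}

Let $\mathrm{IC}$ be the intersection cohomology Hodge module of $\QM^\alpha$. Put $I\Omega^p=\gr^F_{-p}\mathrm{DR}(\mathrm{IC})[p-\dim\QM^\alpha]$ and $I^\alpha_\lambda=\sum_p(-t)^p\chi(I\Omega^p\otimes\CO(\lambda))$.

\begin{te}\label{ic}
For every $G$, the limit of $I^\alpha_\lambda$ as $\alpha\to\infty$ is zero if $\lambda$ is not dominant. For dominant $\lambda$ it equals
$$\frac1{(1-t)^r}\prod_{|\theta|>1}\frac1{(1-t^{|\theta|})(1-t^{|\theta|-1})}\ \prod_\theta\frac{(t^{|\theta|};q)_{\la\lambda,\theta\ra}}{(qt^{|\theta|-1};q)_{\la\lambda,\theta\ra}}\ P_\lambda(q,t).$$
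\end{te}
\pf The transformation $\mC$ factors through the Grothendieck group of equivariant mixed Hodge modules \cite{DM}, \cite{MS}. The restrictions of $\mathrm{IC}[-\dim\QM^\alpha]$ to the strata are known \cite[\S\S3, 4]{FFKM}, \cite[Thm.\ 1.12]{BFGM}. The stalk is a tensor product over the defect points, and the monodromy permutes the factors. A point with defect $\gamma$ contributes one summand $\Q(-e)[-2e]$ for each decomposition $\gamma=\sum n_\theta\theta$, with $e=\sum n_\theta(|\theta|-1)$.

Hence the class of $\mathrm{IC}[-\dim\QM^\alpha]$ is the sum, over all collections $(n_\theta)$, of the $!$-direct images of $\Q(-e)$ from $\CM^{\alpha-\sum n_\theta\theta}\times\prod_\theta\PP^{n_\theta}$. Collecting the simple $\theta$ by means of \eqref{HE}, we get
$$I^\alpha_\lambda=\sum_{(n_\theta)_{|\theta|>1}}H_\lambda^{\alpha-\sum n_\theta\theta}\prod_{|\theta|>1}t^{n_\theta(|\theta|-1)}h_{n_\theta}(\la\lambda,\theta\ra).$$
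Only boundedly many terms contribute to a given power of $t$. It remains to apply Theorem \ref{main}(ii), and \eqref{hgen} with $u=t^{|\theta|-1}$. $\Box$

\begin{rem}
For $G=SL(N)$ the Laumon resolution is small, so $I\Omega^p$ is the direct image of its sheaf of $p$-forms. Theorem \ref{ic} then becomes \cite[Thm.\ 1.6(2)--(4)]{BFS}, including the constant denoted there by $H_0$.
\end{rem}

\section{Lefschetz property of zastava spaces}

In this section we show that $\sigma$ behaves, after direct image to $Z^\beta$, as if it were non-degenerate along the boundary. Fix $\beta\ne0$ and $n\ge1$. Put $m=|\beta|$, $Z=Z^\beta$, and
$$S=\{(f,\varphi)\in\oZ^\beta\times\C^*:\ \varphi^n=\Phi(f)\}\longrightarrow Z.$$
Degrees may now be fractional. The letter $\CC$ stands for either $\CA(S)$ or $\CB(S)$.

On a finite cover of $\bar S$ the $w_{i,k}$ are regular functions, and powers of the $y_{i,k}$ are rational functions. So $\sigma$ has logarithmic poles along $D$ by (Z2), and it defines maps $\CC^p\to\CC^{p+2}$.

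Let $w$ be the mean of all the $w_{i,k}$. Translations give $Z=\A^1\times Z_0$ and $S=\A^1\times S_0$, where the subscript $0$ means $w=0$. Let $\CC_0^p$ be the complexes on $Z_0$ attached to $S_0$. Then $\CC^p$, with the action of $\sigma$, is pulled back from
$$\tilde\CC^p=\CC_0^p\oplus dw\wedge\CC_0^{p-1}.$$
We write $H^i$ for cohomology on $Z_0$, and $H^i_{\{0\}}$ for local cohomology at the vertex.

\begin{te}\label{HL}
For every $k\ge1$ the map $\sigma^k:\CC^{m-k}\to\CC^{m+k}$ is a quasi-isomorphism.
\end{te}
\pf We use induction on $m$. Let $\Sigma\subset Z$ be the union of the supports of the cones of these maps. It is closed, $B_-$-stable and disjoint from $\oZ^\beta$.

\emph{Step 1. For $f\in\Sigma$ the divisor $\pi(f)$ is supported at one point.} Contracting by $T$, we may assume that $f$ lies on the section $\A^\beta$. Suppose that its divisor has several points, with multiplicities $\beta^{(j)}$. By (Z1), a neighbourhood of $f$ is \'etale isomorphic to a neighbourhood of the vertex of $\prod Z^{\beta^{(j)}}$. By (Z2), $\Phi$ is a unit times $\prod\Phi_j$, and $\sigma=\sum\sigma_j+\kappa$, where $\kappa$ is a regular $2$-form pulled back from $\prod\A^{\beta^{(j)}}$. So $\CC^\bullet$ is locally a direct summand of the exterior product of the complexes of the factors.

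Consider derived fibres at the vertex. In each cohomological degree they are finite-dimensional graded spaces. By induction each $\sigma_j$ has the Lefschetz property on them, and so does $\sum\sigma_j$ on their tensor product. This operator has degree $1$, while all terms of $\kappa$ have degree at least $2$. So $\sigma^k$ is triangular with invertible leading term. By Nakayama's lemma $f\notin\Sigma$, a contradiction.

\emph{Step 2. $\Sigma\cap Z_0\subset\{0\}$.} A point $f\in\Sigma$ has a defect at some $z_1\in\A^1$. If the underlying map is not constant, choose $z_2\ne z_1$ in $\A^1$ with $f(z_2)\ne o$. By the Bruhat decomposition, some $u\in U_-$ moves $f(z_2)$ out of the big cell. Then $\pi(uf)$ contains $z_1$ and $z_2$, contrary to Step 1. So the underlying map is constant, and $f$ is a translate of $0$.

\emph{Step 3.} We have $\dim Z_0=2m-1$. By \eqref{saito} and local duality,
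\begin{equation}\label{range}
H^i(\CC_0^p)=0\ \text{ for }i+p>2m-1,\qquad H^i_{\{0\}}(\CC_0^p)=0\ \text{ for }i+p<2m-1.
\end{equation}
By Lemma \ref{weights} and local duality, $H^\bullet(\CA_0^p)$ has degrees $>0$ and $H_{\{0\}}^\bullet(\CA_0^p)$ has degrees $\le0$. Likewise $H^\bullet(\CB_0^p)$ has degrees $\ge0$ and $H_{\{0\}}^\bullet(\CB_0^p)$ has degrees $<0$. In both cases the two ranges are disjoint, so there are exact sequences
$$0\to H^i(\tilde\CC^p)\to H^i(Z_0\setminus0,\tilde\CC^p)\to H^{i+1}_{\{0\}}(\tilde\CC^p)\to0.$$
By Step 2, $\sigma^k$ is an isomorphism on the middle terms. Hence it is injective on $H^i(\tilde\CC^{m-k})$. Its cokernel $C$ is a quotient of $H^i(\tilde\CC^{m+k})$, and it embeds into $H^{i+1}_{\{0\}}(\tilde\CC^{m-k})$ by a map lowering degrees by $k$.

If $C\ne0$, then \eqref{range} gives $m+k-2\le i\le m-k$, so $k=1$ and $i=m-1$. In this case $C$ is a quotient of $dw\wedge H^{m-1}(\CC_0^m)$ and embeds into $H^m_{\{0\}}(\CC_0^{m-1})$. Since $dw$ has degree $1$, the degrees of $C$, lowered by $1$, lie in both of the disjoint ranges. Thus $C=0$. $\Box$

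\begin{cor}\label{vanish}
If $H^i(\CC_0^p)\ne0$, then $i\le\min(p,\,2m-1-p)$. In particular $\CC^p$ has no cohomology in degrees $i\ge m$.
\end{cor}
\pf The bound $i\le2m-1-p$ is \eqref{range}, and it implies $i\le p$ when $p\ge m$. For $p<m$ the complex $\CC_0^p$ is a summand of $\tilde\CC^p\simeq\tilde\CC^{2m-p}$, which has no cohomology above degree $p$ by \eqref{range}. $\Box$

\section{Localization and Macdonald operators}

This section proves Theorem \ref{open}. Put
$$J_\beta=m_0(\oZ^\beta),\qquad J^*_\beta=J_\beta|_{q\to q^{-1}},\qquad c=\prod_{a\in R_+}c_a,\qquad\Delta=\prod_{a\in R_+}\frac{(te^{-a};q)_\infty}{(e^{-a};q)_\infty}.$$
Identify $x=w\tau_\beta\in W_a$ with the point $(z^{\beta_i}wo_i)$, at which $\CO(\lambda)$ has weight $e^{x\lambda}$. The $\bT$-fixed points of $\QM^\alpha$ are those with $0\le\beta\le\alpha$. By Lemma \ref{local}(a),
\begin{equation}\label{loc}
E^\alpha_\lambda=\sum_{w\in W}\ \sum_{\beta+\gamma=\alpha}w\bigl(e^\lambda q^{\la\lambda,\beta\ra}\,c\,J_\beta J^*_\gamma\bigr).
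\end{equation}

\subsection{A recursion}

Consider collections $([v_i])$ with $v_i\in V_i[z,z^{-1}]$ such that $v_i(z)\ne0$ and $([v_i(z)])\in\Fl$ for all $z\in\C^*$. Such a collection has \emph{position $w\tau_\beta$ at $0$} if the lowest terms of the $v_i$ have orders $\beta_i$ and define a point of $B_-wo$. It has \emph{position $w\tau_\beta$ at $\infty$} if the highest terms have degrees $\beta_i$ and define a point of $Bwo$. Let $\mathcal R(x,y)$ be the variety of collections with position $x$ at $0$ and $y$ at $\infty$, and put $\CJ(x,y)=m_y(\mathcal R(x,y))$.

Multiplication of the $v_i$ by powers of $z$ gives $\CJ(x\tau_\eta,y\tau_\eta)=\CJ(x,y)$. The union over $w$ of the $\mathcal R(w\tau_{-\beta},1)$ is $U\times\oZ^\beta$, so
\begin{equation}\label{sph}
\sum_{w\in W}\CJ(w\tau_{-\beta},1)=cJ_\beta .
\end{equation}
The variety $\mathcal R(x,1)$ lies in an affine chart whose coordinates have weights $q^{-k}e^{-\nu}$, with $k\ge0$ and $\nu$ a non-negative combination of simple roots. It contains no $T$-fixed point unless $x=1$, and $\mathcal R(1,1)$ is a point. By Lemma \ref{weights},
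\begin{equation}\label{init}
\CJ(x,1)\in\delta_{x,1}+\sum_{i=1}^re^{-a_i}\,\Z[t][[q^{-1},e^{-a_1},\dots,e^{-a_r}]].
\end{equation}

Fix a simple affine root $a$ with reflection $s$. Write $x\prec sx$ if $x^{-1}a\in R_++\Z\delta$.

\begin{lem}\label{rec}
If $x\prec sx$ and $y\prec sy$, then
\begin{align}
\CJ(x,y)+\CJ(sx,y)&=c_a\CJ(x,y)+c_ac_{-a}\,s\CJ(x,sy),\label{r1}\\
\CJ(x,sy)+\CJ(sx,sy)&=c_a\CJ(x,sy)+s\CJ(x,y).\label{r2}
\end{align}
\end{lem}
\pf For $b\in R$ put $U_{b+k\delta}=\exp(\C e_bz^{-k})$, and let $L\subset G[z,z^{-1}]$ be generated by $U_a$ and $U_{-a}$. Position $x$ at $0$ means membership in the orbit of $x$ under the Iwahori subgroup $\{g\in G[[z]]:g(0)\in B_-\}$. The orbits of $x$ and $sx$ together form one orbit of the minimal parahoric subgroup containing $L$. So the collections with position $x$ or $sx$ at $0$ form an $L$-stable set. It maps equivariantly to $\PP^1$, by taking the components of $\bigotimes v_i$ with weights in $-x\rho+\Z a$. Position $x$ is the fibre over the point fixed by $U_{-a}$. In the same way, the collections with position $y$ or $sy$ at $\infty$ map to $\PP^1$, and position $sy$ is the fibre over the point fixed by $U_a$.

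Let $S_x=\mathcal R(x,y)\cup\mathcal R(x,sy)$ and $S'=S_x\cup S_{sx}$. Then $S'$ is the $L$-equivariant bundle over $\PP^1$ with fibre $S_x$. The bundle whose fibre is the closure of $S_x$ is projective, and localization along its base gives
\begin{equation}\label{bund}
m_v(S')=c_am_v(S_x)+s\bigl(c_am_{sv}(S_x)\bigr),\qquad v\in W_a.
\end{equation}

In the closure of $S'$, the locus with position $y$ or $sy$ at $\infty$ is open and maps to $\PP^1$ as above. Near the point $y$ only position $y$ occurs, so $m_y(S_x)=\CJ(x,y)$. Near the point $sy$, the group $U_{-a}$ identifies this locus with the product of a line and the fibre, and it preserves $S_x$ and $S'$. So $m_{sy}(S_x)=c_{-a}\CJ(x,sy)$. The same formulas hold for $S'$, with $\CJ(x,\cdot)+\CJ(sx,\cdot)$ in place of $\CJ(x,\cdot)$. Substituting in \eqref{bund} for $v=y$ and $v=sy$ gives the two identities. $\Box$

\subsection{Convergence}

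We expand at $q=0$, with coefficients that are polynomials in $t$ and rational functions on $T$. Let $\mathrm{ord}$ denote the order in $q$.

\begin{prop}\label{conv}
Let $\tau$ be any translation in $W_a$.

(a) The orders of $\tau c$, $\tau J_\beta$ and $\tau J_\beta^*$ are non-negative. The coefficient of $t^p$ in $\tau J_\beta$ has order at least $|\beta|-p$.

(b) $\mathrm{ord}\,\tau J^*_\gamma\to\infty$ as $|\gamma|\to\infty$, and $\sum_\gamma\tau(cJ^*_\gamma)=\tau\Delta$.
\end{prop}
\pf The first claim of (a) follows from Lemma \ref{limit}. The form $\sigma$ has weight $q^{-1}$. So Theorem \ref{HL} with $n=1$ shows that the coefficient of $t^{|\beta|-k}$ in $J_\beta$ is $q^k$ times the coefficient of $t^{|\beta|+k}$. This gives the second claim.

For (b) put $K(x,y)=y^{-1}\CJ(x,y)$ and $b=y^{-1}a$. Solving \eqref{r1} and \eqref{r2} gives, for $x\prec sx$ and $y\prec sy$,
\begin{align*}
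K(x,y)&=K(sx,sy)+(c_b-t)K(x,sy),\\
K(sx,y)&=(c_b-1)K(sx,sy)+tK(x,sy).
\end{align*}
Both column sums of this matrix equal $c_b$. Fix a regular dominant $\eta\in\Lambda$, and iterate along a reduced word for $\tau_{-n\eta}$, starting from $y=1$. The roots $b$ that occur are the inversions $a+k\delta$, with $a\in R_+$ and $0\le k<n\la a,\eta\ra$. So $y\prec sy$ at every step. We obtain
$$K(x,1)=\sum_{x'}C_n(x,x')K(x',\tau_{-n\eta}),\qquad\sum_xC_n(x,x')=\prod_{a\in R_+}\ \prod_{0\le k<n\la a,\eta\ra}c_{a+k\delta},$$
where $C_n$ has finitely many nonzero entries in each row and column.

Apply $\tau^{-1}$ and expand at $q=\infty$, where the entries of $\tau^{-1}C_n$ are regular. We have $K(x',\tau_{-n\eta})=\tau_{n\eta}\CJ(x'\tau_{n\eta},1)$, and $\tau_{n\eta}$ multiplies $e^{-a_i}$ by $q^{-n\la a_i,\eta\ra}$. So \eqref{init} shows that, for any $N$ and all large $n$,
$$\tau^{-1}K(x,1)\equiv\tau^{-1}C_n(x,\tau_{-n\eta})\pmod{q^{-N}}\qquad\text{for all }x.$$
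The right side vanishes for all but finitely many $x$. By \eqref{sph}, $\tau^{-1}J_\gamma$ tends to $0$ in the $q^{-1}$-adic topology, and $\sum_\gamma\tau^{-1}(cJ_\gamma)=\tau^{-1}\prod_{a\in R_+,\,k\ge0}c_{a+k\delta}$. Now replace $q$ by $q^{-1}$. $\Box$

\subsection{The eigenvalue problem}

Let $\mathbb K$ be the field generated by the $w\Delta$, $w\in W$, over the rational functions of $q$, $t$ and the $e^\mu$. It is stable under $W_a$. Consider infinite formal sums $\sum_{y\in W_a}f_y[y]$ with $f_y\in\mathbb K$. The group $W_a$ acts on them by $x(f[y])=(xf)[xy]$, so the operators \eqref{DL} act as well. They commute with the shifts $D_\eta:f[y]\mapsto f[y\tau_\eta]$.

Let $\Delta_y\in\mathbb K$ be the product of the $c_{-b}$ over all positive affine roots $b\in y(R_-+\Z\delta)$. Then $c\Delta_1=\Delta$ and $\Delta_{y\tau_\eta}=\Delta_y$, while $\Delta_{sy}=c_{-a}\,s\Delta_y$ for $y\prec sy$. Put
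$$\Psi(x)=\sum_y\CJ(x,y)\Delta_y[y],\qquad\Psi=\sum_{w\in W}\Psi(w).$$

\begin{prop}\label{eigen}
One has $\Psi=\sum_{w\in W,\,\beta\in\Lambda_+}w(\Delta J_\beta)[w\tau_\beta]$, and
\begin{equation}\label{feig}
f(Y)\Psi=\sum_\eta f_\eta t^{-|\eta|}D_{-\eta}\Psi,\qquad f\in\Z[\Lambda]^W.
\end{equation}
\end{prop}
\pf Multiply \eqref{r1} by $\Delta_y$ and \eqref{r2} by $\Delta_{sy}$. Together they say that $\Psi(x)+\Psi(sx)=(1+s)(c_a\Psi(x))$. In other words, $T_i\Psi(x)=\Psi(s_ix)$ whenever $x\prec s_ix$. In particular $\Psi$ is $W$-invariant and equals $\sum_wT_w\Psi(1)$. Its coefficient at $[\tau_\beta]$ is $\Delta J_\beta$ by \eqref{sph}, which gives the first formula.

For dominant $\eta$ the inversions of $\tau_{-\eta}$ lie in $R_++\Z\delta$. So $T_{\tau_{-\eta}}\Psi(1)=\Psi(\tau_{-\eta})=D_{-\eta}\Psi(1)$. Hence $Y^\eta\Psi(1)=t^{-|\eta|}D_{-\eta}\Psi(1)$ for all $\eta\in\Lambda$. Since $f(Y)$ commutes with the $T_w$, we get \eqref{feig}. $\Box$

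\medskip\noindent{\it Proof of Theorem \ref{open}}: The character $E^\alpha_\lambda$ is a $W$-invariant Laurent polynomial. By \eqref{loc} and Lemma \ref{limit}, it has no negative powers of $q$, and its weights lie in the convex hull of $W\lambda$. By Proposition \ref{conv}, the sum of the terms of \eqref{loc} over all $w,\beta,\gamma$ converges, and it still converges after any $x\in W_a$ is applied to each term. So $E_\lambda=\sum_\alpha E^\alpha_\lambda$ is an element of $\Z[[q,t]][P]^W$. The group $W_a$ acts continuously on Laurent polynomials with a fixed finite set of weights. Summing over $\gamma$ first, we find
$$xE_\lambda=\sum_{w,\beta}xw\bigl(e^\lambda q^{\la\lambda,\beta\ra}\Delta J_\beta\bigr)=\mathrm{ev}(x\Psi),\qquad\text{where}\quad\mathrm{ev}\Big(\sum f_y[y]\Big)=\sum f_ye^{y\lambda}.$$
The operator $f(Y)$ is a finite combination of elements of $W_a$ with rational coefficients, and $\mathrm{ev}\circ D_\eta=q^{\la\lambda,\eta\ra}\mathrm{ev}$. So \eqref{feig} shows that $E_\lambda$ satisfies \eqref{eig}. Thus $E_\lambda$ is a multiple of $P_\lambda$, and it remains to show that the coefficient of $e^\lambda$ is $1$.

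Let $G'$ be the derived group of the Levi subgroup with simple roots $\{a_i:\lambda_i=0\}$, and mark objects for $G'$ by a prime. Take a cocharacter $\xi$ of $T$ with $\la a_i,\xi\ra=0$ if $\lambda_i=0$, and $\la a_i,\xi\ra<0$ otherwise. Apply Lemma \ref{limit} to the localization formula for $e^{-\lambda}E^\alpha_\lambda$. The fixed points $w\tau_\beta$ with $w\lambda\ne\lambda$ drop out. The others give the localization formula for the space $\CM'^\alpha$ of maps to the $\xi$-fixed component $\Fl'\ni o$, on which $\CO(\lambda)$ is trivial with weight $e^\lambda$. So the coefficient of $e^\lambda$ in $E^\alpha_\lambda$ is $\chi(\mC(\CM'^\alpha))$. By Katz's theorem \cite{Kz}, if the number of points of a variety over finite fields $\mathbb F_t$ is a polynomial in $t$, then $\chi(\mC)$ is that polynomial.

Based maps to $\Fl'$ are rational functions $n(z)\in U'$ with $n(\infty)=1$. By partial fractions and induction on a central series, they correspond bijectively to finitely supported families of cosets in $U'(\CO_v)\backslash U'(K_v)$. Here $v$ runs over the closed points of $\A^1$, with local rings $\CO_v\subset K_v$. By the Gindikin--Karpelevich formula \cite{La}, the generating function of these cosets by degree is
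$$\prod_\theta\frac{1-(t^{|\theta|-1}u^\theta)^{\deg v}}{1-(t^{|\theta|}u^\theta)^{\deg v}},$$
where $\theta$ runs over the positive coroots of $G'$. The Euler product over $\A^1$ gives
$$\sum_\alpha|\CM'^\alpha(\mathbb F_t)|\,u^\alpha=|\Fl'(\mathbb F_t)|\prod_\theta\frac{1-t^{|\theta|}u^\theta}{1-t^{|\theta|+1}u^\theta}.$$
Since $|\Fl'(\mathbb F_t)|=\prod_\theta(1-t^{|\theta|+1})/(1-t^{|\theta|})$, the $t$-adic value at $u=1$ is $1$. $\Box$

\begin{rem}
On $W$-invariant sums, $f(Y)$ acts as a Macdonald difference operator. So by Proposition \ref{eigen} the series $\sum_\beta\Delta J_\beta[\tau_\beta]$ is a formal eigenfunction of these operators. This is an analogue for all $G$ of \cite[Thm.\ 1.4]{BFS}, with the equation written in the equivariant variables.
\end{rem}

\section{Du Bois complexes as minimal extensions}

To prove Theorem \ref{main}(i) we must improve Corollary \ref{vanish} by one degree. We keep the notation of Section 4 and assume that $\beta$ is \emph{not a multiple of a simple coroot}. Let $M=\{\Phi=1\}\subset\oZ^\beta$. It is the product of $\A^1$ and a smooth affine variety $M_0$ of dimension $2m-2$, so $H^k(M)=0$ for $k>2m-2$.

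Choose $j$ with $\la\beta^*,a_j^\vee\ra>0$. Since $\beta^*$ is not proportional to $a_j$, there is a cocharacter $\xi$ of $T$ with $\la\beta^*,\xi\ra=0$ and $\la a_j,\xi\ra>0$. Through $\xi$, the group $\Gamma=\C^*$ acts on $M$. Let $V_i^+\subset V_i$ be the sum of the weight spaces of weights $\nu-\omega_i$ with $\la\nu,\xi\ra\ge0$. The attracting set of $\Gamma$ in $M$ is the smooth closed subvariety $M^+=\{v_i\in V_i^+[z]\text{ for all }i\}$. It is an affine bundle over $M^\Gamma$.

\begin{lem}\label{sweep}
The map $\C\times M^+\to M$, $(s,f)\mapsto\exp(se_{-a_j})f$, is proper. Consequently the Gysin map $H^\bullet(M^+)\to H^\bullet(M)$ is zero.
\end{lem}
\pf Consider all collections $v=(v_i)$ representing points of $\CM^\beta$. Each can be moved into $\oZ^\beta$ by an element of $G$, unique up to $U_-$. So $\Phi$ extends to a $G$-invariant nowhere vanishing function of $v$, homogeneous of degree $\la\beta^*,a_i^\vee\ra$ in $v_i$. Being a unit, it is also invariant under the group $SL_2$ acting on binary forms. For any choice of norms, the function
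$$\|\Phi\|=|\Phi(v)|\prod_i\|v_i\|^{-\la\beta^*,a_i^\vee\ra}$$
extends continuously by zero from $\CM^\beta$ to $\QM^\beta$. Indeed, this is clear where there is no defect at $\infty$, and $SL_2$ moves any point to that locus.

Suppose that $\exp(s_ke_{-a_j})f_k\to f\in M$, with $f_k\in M^+$ and $s_k\to\infty$. The space $V_i^+$ is stable under $TU_{a_j}$. So $\exp(se_{-a_j})V_i^+$ tends to $\dot s_jV_i^+$, where $\dot s_j\in G$ represents the simple reflection. Hence $v=\dot s_j^{-1}f$ has $v_i\in V_i^+[z]$.

Put $v_i(\varepsilon)=\varepsilon^{\la\omega_i,\xi\ra}\xi(\varepsilon)v_i$. The value $\Phi(v(\varepsilon))\ne0$ does not depend on $\varepsilon$, because $\la\beta^*,\xi\ra=0$. The limits $v_i(0)$ exist. For $i\ne j$ the top coefficient of $v_i$ is a nonzero multiple of $o_i$, so $v_i(0)\ne0$. The top coefficient of $v_j$ has weight $a_j-\omega_j$, so it tends to zero. If $v_j(0)\ne0$, the limit quasi-map has a defect at $\infty$, and $\|\Phi\|\to0$. If $v_j(0)=0$, then $\|\Phi\|$ stays bounded and $\|v_j(\varepsilon)\|^{\la\beta^*,a_j^\vee\ra}\to0$. In both cases $\Phi(v(\varepsilon))\to0$, a contradiction.

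So the map is proper. The Gysin map therefore factors through that of $\{0\}\times M^+\subset\C\times M^+$, which is zero. $\Box$

\begin{prop}\label{top}
If $\beta$ is not a multiple of a simple coroot, then $\CA^p(\oZ^\beta)$ has no cohomology in degrees $i\ge m-1$.
\end{prop}
\pf Let $n$ be the degree of $\Phi$. Then $\varphi$ has degree $1$ and $S_0\simeq\C^*\times M_0$. The complex $\CA^p(\oZ^\beta)$ is a summand of $\CA^p(S)$. So by Corollary \ref{vanish} it suffices to show that $N^p=H^{m-1}(\CA_0^p)$ vanishes for $p=m-1$ and $p=m$; for other $p$ it is already zero.

\emph{Step 1. $H^{m-1}(\CB_0^m)_0=0$.} By Lemma \ref{weights}(c) and the K\"unneth formula, this space is $\gr_F^{m-1}H^{2m-2}(M)$. The same lemma and Corollary \ref{vanish} give
\begin{equation}\label{hodge}
\gr_F^pH^k(M)=0\qquad\text{for }k>2p.
\end{equation}

Let $\upsilon\in H^2_\Gamma(\mathrm{pt})$ be the generator. By the localization theorem, the equivariant Gysin map
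$$g:\ H^\bullet(M^\Gamma)[\upsilon]=H^\bullet_\Gamma(M^+)\to H_\Gamma^\bullet(M)$$
becomes surjective after inverting $\upsilon$. By Lemma \ref{sweep} its image lies in $\upsilon H^\bullet_\Gamma(M)$. Consider a component of $M^\Gamma$, lying in a component of $(\oZ^\beta)^\Gamma$ of dimension $2m'$. It is the product of $\A^1$ and an affine variety of dimension $2m'-2$. Its attracting set has codimension $m-m'$, since $\Gamma$ preserves $\sigma$. So $g(H^\bullet(M^\Gamma))$ lies in cohomological degrees at most $2m-2$.

It follows that for each $h\in H_\Gamma^{2m-2}(M)$ we have $\upsilon^kh\in\upsilon^{k+1}H^\bullet_\Gamma(M)$ for some $k$. Now use the exact sequence of mixed Hodge structures
$$H_\Gamma^{l-2}(M)(-1)\xrightarrow{\ \upsilon\ }H^l_\Gamma(M)\to H^l(M)\to H_\Gamma^{l-1}(M)(-1)\xrightarrow{\ \upsilon\ }H_\Gamma^{l+1}(M).$$
It shows that $\upsilon$ is injective in degrees $\ge2m-2$, so $h$ is divisible by $\upsilon$. Hence $H^{2m-2}(M)$ embeds into $H_\Gamma^{2m-3}(M)(-1)$. By the Leray spectral sequence, $\gr_F^{m-2}H_\Gamma^{2m-3}(M)$ is built from subquotients of the spaces $\gr_F^{m-2-l}H^{2m-3-2l}(M)$, $l\ge0$. These vanish by \eqref{hodge}.

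\emph{Step 2.} By Lemma \ref{weights}(b), $N^p$ has positive degrees. Fix a degree $k\ge1$ and put $\nabla=d-k\,d\varphi/\varphi$. On $\bar S_0$ the function $\varphi$ vanishes exactly along $D$. So multiplication by $\varphi^k$ is a map of complexes
$$\bigl(\Omega^\bullet(\log D),d\bigr)\to\bigl(\Omega^\bullet(\log D)(-D),\nabla\bigr).$$
It is a quasi-isomorphism, because it amounts to allowing poles of higher order along $D$ \cite[\S2]{EV}. It takes degree $0$ to degree $k$. Compare the spectral sequences of the filtrations by the order $p$ of forms, in these two degrees.

For the source, $E_1^{p,2m-1-p}=0$ for $p\le m$, by Corollary \ref{vanish} and Step 1. So the hypercohomology $\mathbb H^{2m-1}$ lies in filtration $m+1$. The same is then true for the target, and therefore $E_\infty^{m,m-1}=0$ there. By Corollary \ref{vanish}, no differential leaves this position, and the only one entering it is $\nabla:N^{m-1}_k\to N_k^m$. So this map is surjective.

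Let $\iota$ be contraction with the Euler vector field. In degree $k$ we have $d\iota+\iota d=k$ and $\nabla\iota+\iota\nabla=0$. Since $\iota N^{m-1}\subset N^{m-2}=0$, we get $\iota N^m_k=\iota\nabla N_k^{m-1}=0$. Also $dN^m\subset N^{m+1}=0$. So $N^m_k=0$, and then $N^{m-1}_k=\iota dN^{m-1}_k=0$. $\Box$

\medskip\noindent{\it Proof of Theorem \ref{main}(i)}: Let $\beta$ be as above and $Z=Z^\beta$. We first show that
\begin{equation}\label{DBZ}
\mathcal H^i(\uO_Z^p)=0\ \text{ for }i\ge m-1,\qquad H^i_{\{0\}}(Z,\uO^p_Z)=0\ \text{ for }i\le m.
\end{equation}
The stratification by defect filters $\uO_Z^\bullet$ by the finite direct images of $\CA^\bullet(\oZ^{\beta-\gamma})\boxtimes\Omega^\bullet_{\A^\gamma}$, for $0\le\gamma\le\beta$. The first claim follows from Proposition \ref{top} for $\gamma=0$, from Corollary \ref{vanish} for $0<\gamma<\beta$, and from $m\ge2$ for $\gamma=\beta$.

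For $\gamma\ne\beta$, Corollary \ref{vanish} for $\CB$ and duality show that the local cohomology of the piece at $0$ vanishes in degrees up to $|\beta-\gamma|+|\gamma|=m$. The piece with $\gamma=\beta$ has local cohomology in degree $m$ only. So it remains to see that the restriction
$$H^m_{\{0\}}(\uO^p_Z)\to H^m_{\{0\}}(\Omega^p_{\A^\beta})$$
is zero. Choose $i$ with $\beta_i>0$, and pull back further along the finite map $\A^1\times\A^{\beta-a_i^\vee}\to\A^\beta$. This pull-back is injective, since it is split by the trace. The composite factors through the local cohomology in degree $m$ of $\Omega^p$ on $Z^{a_i^\vee}\times\A^{\beta-a_i^\vee}\simeq\A^{m+1}$, which is zero. This proves \eqref{DBZ}.

Since $Z$ is a cone, the second claim of \eqref{DBZ} says that the dual $R\mathcal Hom(\uO^p_Z,\omega_Z^\bullet)[-2m]$ has cohomology only in degrees $\le m-1$.

Now let $x$ be a scheme point of the singular locus of $\QM^\alpha$, of codimension $c$. Let $\gamma^{(1)},\dots,\gamma^{(k)}$ be those defects of a general closed point of $\bar x$ which are not multiples of simple coroots. The zastava space of a multiple of a simple coroot is an affine space. So by Lemma \ref{local}(b), $k\ge1$, and $\QM^\alpha$ is locally the product of $\prod Z^{\gamma^{(j)}}$ and a smooth variety. By \eqref{strat}, $c\ge\sum(2|\gamma^{(j)}|-1)$.

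By the K\"unneth formula and \eqref{DBZ}, $\uO^p$ has cohomology at $x$ only in degrees up to $\sum(|\gamma^{(j)}|-2)\le(c-3)/2$. Its dual has cohomology only in degrees up to $\sum(|\gamma^{(j)}|-1)\le(c-1)/2$. By local duality, $H^i_x(\uO^p)=0$ for $i<(c+1)/2$. These two bounds give \eqref{ICcond}. $\Box$

\section{The scheme of arcs}

Finally we compare the results with \cite[Conj.\ 1.8]{BFS}. Let $\bQ$ be the quotient by $T$ of the scheme of formal arcs in the affine closure of $G/U_-$ that generically lie in $G/U_-$. Its $G[[z]]$-orbits $\bQ^\alpha$, $\alpha\in\Lambda_+$, have codimension $2|\alpha|$. The conjecture concerns the minimal extension of $\Omega^p_{\bQ^0}$ for the perversity $|\alpha|$. We understand it through the conditions of \cite{AB}: at the generic point of $\bQ^\alpha$, $\alpha\ne0$, the stalk lies in degrees $<|\alpha|$ and the local cohomology in degrees $>|\alpha|$. Put
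$$\mathbf H_\lambda=\sum_p(-t)^p\chi\bigl(\bQ,j_{!*}\Omega^p\otimes\CO(\lambda)\bigr).$$
The conjecture says that for dominant $\lambda$ this is a factor independent of $\lambda$ times the expression in Theorem \ref{ic}.

\begin{prop}\label{counter}
Let $G=SL(3)$ and $v=P_{\omega_1}/(1-q)$. Then, modulo $t^2$,
$$\mathbf H_0\equiv1+2t,\qquad\mathbf H_{\omega_1}\equiv(1+t)v.$$
These values agree with \eqref{mainf}. Their ratio is $(1-t)v$, whereas the conjecture predicts $(1-t+qt)v$.
\end{prop}
\pf Here $\bQ$ consists of pairs of nonzero series $x(z),y(z)\in\C^3[[z]]$ with $x(z)\cdot y(z)=0$, each up to a scalar. The bigraded coordinate ring $A$ is the union of the rings of jet schemes of a quadric cone in $\C^6$. These jet schemes are integral complete intersections \cite{Mu}. The locus $\{\mathrm{ord}\,x\ge k,\ \mathrm{ord}\,y\ge l\}$ has codimension $2(k+l)$ in all sufficiently high ones. So locally free sheaves on $\bQ$ have no local cohomology along $\bQ^\alpha$ in degrees below $2|\alpha|$. In particular $j_{!*}\CO=\CO$.

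Let $\Pi$ be the ambient product of two projective spaces. There are exact sequences
$$0\to\bigoplus\CO(-1,-1)\to\Omega^1_\Pi|_\bQ\to\Omega^1_\bQ\to0,\qquad0\to\Omega^1_\Pi|_\bQ\to\bigoplus\CO(-1,0)\oplus\bigoplus\CO(0,-1)\to\CO^2\to0,$$
where the sums run over the equations and over the coordinates respectively. The first shows that the local cohomology of $\Omega^1_\bQ$ along $\bQ^\alpha$ vanishes below degree $2|\alpha|-1$. This is the required condition when $|\alpha|\ge2$. When $|\alpha|=1$, one of $x(0)$, $y(0)$ is nonzero, and $\Omega^1_\bQ$ is locally free. Hence $j_{!*}\Omega^1=\Omega^1_\bQ$.

Exhaust $\bQ$ by the quasi-compact open sets $\{\mathrm{ord}\,x<k,\ \mathrm{ord}\,y<k\}$. The same depth estimate gives $R\Gamma(\bQ,\CO(k_1,k_2))=A_{k_1,k_2}$, compatibly with direct sums. This space is zero if $k_1<0$ or $k_2<0$. So $\chi(\CO)=1$ and $\chi(\CO(1,0))=v$. The two sequences give $\chi(\Omega^1_\bQ)=-2$ and $\chi(\Omega_\bQ^1(1,0))=v-2v=-v$, which proves the congruences. The ratio predicted by the conjecture is $v(1-t)(1-t^2)/(1-qt)$. $\Box$

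\medskip
The theorems of \cite{BFS} on Laumon spaces are not affected. What fails, with this meaning of $j_{!*}$, is the equivalence asserted there between those theorems and the conjecture for $SL(N)$. Theorem \ref{main} and Proposition \ref{counter} suggest the following corrected form, which we leave open.

\begin{prob}
Show that $\mathbf H_\lambda$ equals the right side of \eqref{mainf} for dominant $\lambda$, and vanishes otherwise. By Theorem \ref{main}, this amounts to showing that the Euler characteristic of the minimal extension commutes with the passage from $\QM^\alpha$ to $\bQ$.
\end{prob}

\end{document}
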